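\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tV}{\widetilde V}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{flushleft}
{\large\bf Vortex dynamics for 2D Euler flows with a free surface}\\[2em]
{\bf Abstract:}
Vortices submerged in a two-dimensional ideal fluid are commonly modelled by point vortices coupled to the water wave equations. We derive this model from the free boundary Euler equations. Given a regular solution of the model on an arbitrary compact time interval, we replace its point vortices by cores of small size $\eps$, of any shape and with possibly unbounded vorticity. The resulting Euler flow exists on the whole interval, its vorticity stays $\eps$-close to the point vortices in the $2$-Wasserstein distance, and its surface is reproduced up to an error of order $\eps^2$. With surface tension, this holds in Sobolev spaces. Without surface tension, it holds in Gevrey classes of order less than two, and no Taylor sign condition is needed. We also show that the pressure does not converge: arbitrarily small cores can violate the Taylor sign condition although the point vortex solution satisfies it.
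\end{flushleft}

\section{Introduction}

This paper deals with small vortices that move below the free surface of a two-dimensional ideal fluid. We show that the Euler equations can be solved on a time interval that does not shrink with the size of the vortices, and that the solutions converge at an explicit rate to those of the water wave system with point vortices.

In a fixed domain, the passage from concentrated vorticity to point vortices is well understood. It was justified for cores of arbitrary shape by Marchioro and Pulvirenti \cite{MP83,MP93}; see \cite{BM18} for later refinements. Ceci and Seis \cite{CS21,CS22} recast the argument as a stability estimate in the Wasserstein distance $W_2$ and extended it to unbounded vorticity. Their estimate ignores the motion inside the cores. All it asks of the surroundings is a velocity field that is Lipschitz near each core. This makes it a natural starting point for a problem in which the surroundings are themselves unknown.

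Point vortices below a free surface have a theory of their own. The coupled system is Hamiltonian \cite{RW93}, and it has travelling wave solutions \cite{SWZ13}, whose stability is studied in \cite{VWW20,SWZ26}. For gravity waves, Su proved local well-posedness and long time existence results \cite{Su20} and showed that the vortices can make the Taylor coefficient change sign \cite{Su23}. Global solutions with a retreating vortex pair were recently obtained by Su, Su and Wang \cite{SSW26}. In these works on the Cauchy problem, the point vortices are part of the model. Their relation to Euler flows with concentrated vorticity has been established for special steady solutions, by Shatah, Walsh and Zeng \cite{SWZ13} and more recently by Du and Zou \cite{DZ26}. As far as we know, no derivation of the time-dependent model is available, not even for one vortex and a short time.

There are two obstacles. First, the existence theory for rotational free surface flows \cite{Li05,CoSh07,SZ11} gives a lifespan in terms of norms that control $\|\nabla u\|_{L^\infty}$, and this quantity is at least of order $\eps^{-2}$ for a core of size $\eps$. Second, the surface does feel the motion inside the cores. A core that is not round has a quadrupole moment of order $\eps^2$, which changes on the time scale $\eps^2$. Its contribution to the acceleration of the surface is therefore of order one. We prove in Proposition \ref{P1} that this effect can reverse the sign of the normal derivative of the pressure, on which the Sobolev theory of gravity waves rests \cite{Eb87,Wu97}.

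Our main results, Theorems \ref{T1} and \ref{T2}, justify the model on every compact time interval on which it has a regular solution. They cover any number of vortices of either sign, and large, possibly overhanging waves. Neither a profile nor a symmetry is imposed on the cores.

The proof builds on the concentration estimate of \cite{MP83,CS21}. In conformal coordinates, the vorticity acts on the surface through a single smooth source term $S$. The $W_2$ estimate shows that $S$ is $\eps^2$-close to its point vortex counterpart. The antisymmetry of the Biot--Savart kernel, on which that estimate is based, also shows that $\partial_tS$ is bounded, although it need not converge. We then prove a stability estimate for the surface that requires precisely these two facts. For this, we remove the non-convergent term by a change of unknown. We use holomorphic variables in the tradition of \cite{Wu97,Dy01,HIT16}. The symmetrization of the capillary terms is a concrete version of the one in \cite{ABZ11}. Gevrey spaces were already used in \cite{Su23} to dispense with the Taylor condition for point vortices, and the exponentially decreasing radius goes back to Levermore and Oliver \cite{LO97}.

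Section \ref{S2} describes the two systems and contains the statements. All proofs are given in Section \ref{S3}.

\section{Mathematical setting and result}\label{S2}

We identify $\R^2$ with $\C$. At time $t$, the fluid fills an infinitely deep domain $\Omega_t$ below an asymptotically flat curve. Its velocity $u=u_1+iu_2$ and pressure $\mathsf p$ satisfy
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla\mathsf p=-ge_2,\quad\nabla\cdot u=0\quad\text{in }\Omega_t,\qquad \mathsf p=-\sigma\kappa\quad\text{on }\partial\Omega_t,
\end{equation}
and the surface $\partial\Omega_t$ moves with the fluid. Here $g\ge0$ is the gravity, $\sigma\ge0$ the surface tension, and $\kappa$ the curvature, counted positive in troughs. The vorticity $\omega=\partial_1u_2-\partial_2u_1$ solves
\begin{equation}\label{transport}
\partial_t\omega+\nabla\cdot(u\omega)=0.
\end{equation}
It will always vanish near the surface, so that the boundary conditions have a classical meaning. In the interior, the equations are understood in the sense of distributions.

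We call $f\in L^2(\R)$ \emph{holomorphic} if $\hat f$ is supported in $\{\xi\le0\}$, and we identify such a function with its holomorphic extension to the lower half-plane $\C_-$. Let $P$ be the orthogonal projection onto the holomorphic functions and let $Q=1-P$, so that $\overline{Pf}=Q\bar f$. Points of $\C_-$ are written as $w=\alpha+i\beta$. We parametrize the fluid by the conformal map $Z(t,\cdot):\C_-\to\Omega_t$ for which $Z-w$ is holomorphic in this sense, and we set
\[
\Psi=Z^{-1},\qquad q=(\partial_wZ)^{-1/2},
\]
with $q\to1$ at infinity.

For a fluid at rest at infinity, the Biot--Savart law takes the form
\begin{equation}\label{BS}
\bar u(z)=V(\Psi(z))+\int G(\Psi(z),\zeta)\,\omega(\zeta)\,d\zeta,\qquad G(w,\zeta)=\frac1{2\pi i}\frac{\Psi'(\zeta)}{w-\Psi(\zeta)},
\end{equation}
where $d\zeta$ is the area measure and $V$ is holomorphic. Indeed, the kernel
\[
\Gamma(z,\zeta)=G(\Psi(z),\zeta)-\frac1{2\pi i(z-\zeta)}
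\]
has a removable singularity on the diagonal, and \eqref{BS} says that
\begin{equation}\label{ub}
u=K*\omega+u^b,\qquad K(z)=\frac{iz}{2\pi|z|^2},\qquad \overline{u^b}=V\circ\Psi+\int\Gamma(\cdot,\zeta)\,\omega(\zeta)\,d\zeta .
\end{equation}
The field $u^b$ is free of divergence and curl. The state of the fluid is thus the triple $(Z,V,\omega)$. On the real line, we have
\begin{equation}\label{US}
U:=\bar u\circ Z=V+S,\qquad S:=\int G(\cdot,\zeta)\,\omega(\zeta)\,d\zeta,\qquad PS=0.
\end{equation}

In the \emph{water wave system with point vortices}, the vorticity is $\sum_{j=1}^Na_j\delta_{Y_j(t)}$ with constants $a_j\ne0$. The velocity is given by \eqref{BS}, the equations \eqref{euler} and the kinematic condition hold away from the points $Y_j$, and
\begin{equation}\label{pv}
\frac{dY_i}{dt}=\sum_{j\ne i}a_jK(Y_i-Y_j)+u^b(Y_i).
\end{equation}
All other quantities belonging to a solution of this system carry the superscript $0$.

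To measure regularity, we fix $\vartheta\in(\frac12,1)$ and let $H^s_\rho$ be the space with norm
\[
\|f\|_{s,\rho}=\big\|e^{\rho\jb\xi^\vartheta}\jb\xi^s\hat f\big\|_{L^2(\R)},\qquad\jb\xi=(1+\xi^2)^{1/2}.
\]
\emph{If $\sigma>0$, we always take $\rho=0$}, which gives the usual Sobolev spaces. \emph{If $\sigma=0$, we take $\rho>0$}, which gives Gevrey classes of order $1/\vartheta<2$. A solution of either system on $[0,T]$ is \emph{regular of order $n$} if the following holds.
\begin{itemize}
\item[(i)] The functions $q-1$, $q^{-1}-1$ and $V$ are bounded in $H^n_\rho$ for some such $\rho$, and $Z-w$ and $V$ are Lipschitz in time with values in $L^2(\R)$.
\item[(ii)] The surface does not touch itself: $|Z(t,w)-Z(t,w')|\ge c|w-w'|$ for all $t,w,w'$ and some $c>0$.
\item[(iii)] The vorticity has compact support in $\{(t,z):t\in[0,T],\,z\in\Omega_t\}$. In the Euler case it is bounded in $L^p$ for some $p>2$, and in the point vortex case the $Y_j(t)$ are distinct.
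\end{itemize}

From now on, we fix an integer $k\ge10$ and a point vortex solution $(Z^0,V^0,Y_1,\dots,Y_N)$ that is regular of order $k+4$ on $[0,T]$, with $\rho=\rho_0$ in (i). The time $T<\infty$ is arbitrary. Every sufficiently regular initial state generates such a solution for some $T>0$, see Remark \ref{R2}.

We also fix $p\in(2,\infty]$ and $\gamma>0$. The initial vorticity for the Euler equations is $\omega^\ini=\sum_i\omega^\ini_i$, where
\begin{equation}\label{data}
\frac{\omega_i^\ini}{a_i}\ge0,\qquad\int\omega_i^\ini\,dz=a_i,\qquad\spt\omega_i^\ini\subset B_\eps(X_i^\ini),\qquad\|\omega_i^\ini\|_{L^p}\le\eps^{-\gamma},
\end{equation}
and $X_i^\ini=a_i^{-1}\int z\,\omega_i^\ini\,dz$ is the center of vorticity. The remaining initial error is
\[
d_0=\|Z^\ini-Z^0(0)\|_{L^2}+\|q^\ini-q^0(0)\|_{k+1,\rho_0}+\|V^\ini-V^0(0)\|_{k+1,\rho_0}+\sum_i|X_i^\ini-Y_i(0)|.
\]
The notation $A\lesssim B$ stands for $A\le CB$, where $C$ depends only on the point vortex solution and on $T,k,\vartheta,\rho_0,g,\sigma,p,\gamma$. We recall that $W_2(m,\delta_Y)^2=\int|z-Y|^2\,dm$ for a probability measure $m$.

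Our first result states that the Euler flow exists up to time $T$ and that its cores follow the point vortices.

\begin{theorem}\label{T1}
There is a constant $c\gtrsim1$ with the following property. If \eqref{data} holds and $\eps+d_0\le c$, then the free boundary Euler equations have a solution with data $(Z^\ini,V^\ini,\omega^\ini)$ that is regular of order $k$ on $[0,T]$. Its vorticity is $\omega=\sum_i\omega_i$, where $\omega_i$ has the sign of $a_i$ and solves \eqref{transport} with datum $\omega_i^\ini$. For all $i$ and all $t\in[0,T]$,
\[
W_2\left(\frac{\omega_i(t)}{a_i},\delta_{Y_i(t)}\right)\lesssim\eps+d_0,\qquad\max_{z\in\spt\omega_i(t)}|z-Y_i(t)|\lesssim\eps^{1/4}+d_0 .
\]
If $p=\infty$, this is the only regular solution of order $k$ with these data and bounded vorticity.
\end{theorem}

The surface and the centers $X_i(t)=a_i^{-1}\int z\,\omega_i(t)\,dz$ are approximated to higher order.

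\begin{theorem}\label{T2}
For all $t\in[0,T]$, the solution of Theorem \ref{T1} satisfies
\[
\|Z(t)-Z^0(t)\|_{H^{k+1}(\R)}+\|U(t)-U^0(t)\|_{H^k(\R)}+\sum_i|X_i(t)-Y_i(t)|\lesssim\eps^2+d_0 .
\]
\end{theorem}

The most natural way to compare the two systems is to spread out the vortices and to leave the surface and its normal velocity as they are. In this case, the initial error is negligible.

\begin{cor}\label{C1}
Suppose that \eqref{data} holds with $\eps$ sufficiently small and $X_i^\ini=Y_i(0)$, and that $Z^\ini=Z^0(0)$. There is exactly one $V^\ini$ for which the initial normal velocity of the surface equals that of the point vortex solution. For this choice, Theorems \ref{T1} and \ref{T2} apply with $d_0\lesssim\eps^2$.
\end{cor}

The convergence does not extend to the pressure. We consider the Taylor coefficient $A=-\partial_\beta(\mathsf p\circ Z)|_{\beta=0}$, whose positivity is the Taylor sign condition. Its initial value is determined by the initial state.

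\begin{prop}\label{P1}
Let $\sigma=0$, $Z^\ini=Z^0(0)=w$ and $V^\ini=V^0(0)=0$, and consider a single vortex of strength $a$ at $Y(0)=-i$. Let $\omega^\ini(z)=a\eps^{-2}\chi((z+i)/\eps)$, where $\chi$ is a bounded probability density on the unit disc with center of mass $0$. Then, at time $t=0$,
\[
\min_\alpha A^0(\alpha)=A^0(0)=g-\frac{3a^2}{8\pi^2},\qquad\lim_{\eps\to0}A(0)=g-\frac{(3+4\re\Theta)\,a^2}{8\pi^2},
\]
where $\Theta=\iint\frac{\zeta-\zeta'}{\bar\zeta-\bar\zeta'}\,\chi(\zeta)\chi(\zeta')\,d\zeta\,d\zeta'$.
\end{prop}

The formula for $A^0$ is due to Su \cite{Su20}. If $\chi$ is uniform on a thin horizontal rectangle, then $\Theta$ is as close to $1$ as we wish. Hence, whenever $3a^2<8\pi^2g<7a^2$, the point vortex satisfies the Taylor condition strictly, while suitable cores violate it for every small $\eps$.

\begin{remark}
Proposition \ref{P1} is the reason why we leave the Sobolev scale when $\sigma=0$. Where the Taylor condition fails, one expects perturbations of wave number $\xi$ to grow like $\exp(ct|\xi|^{1/2})$, which corresponds to the threshold $\vartheta=\frac12$. We do not prove that this threshold is optimal.
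\end{remark}

\section{Proofs}\label{S3}

For any quantity $f$, we write $\delta f=f-f^0$. We abbreviate $\|\cdot\|_*=\|\cdot\|_{k+4,\rho_0}$. The Fourier transform of $G(\cdot,\zeta)$ is a constant multiple of $\Psi'(\zeta)e^{-i\xi\Psi(\zeta)}\mathbf 1_{\{\xi>0\}}$, which decays exponentially. Therefore $\zeta\mapsto G(\cdot,\zeta)$ is a holomorphic map with values in $H^{k+4}_{\rho_0}$. This observation is enough to deduce the corollary from the theorems.

\begin{proof}[Proof of Corollary \ref{C1}]
The normal velocity is $-\im(UZ_\alpha)/|Z_\alpha|$, so we need $\im(q^{-2}(\delta V+\delta S))=0$. A holomorphic function $f$ satisfies $f=2iP\im f$. Hence the only solution is $\delta V=-2iq^2P\im(q^{-2}\delta S)$. We expand $G$ around $Y_j(0)$. The linear term integrates to zero against $\omega_j^\ini$, and thus $\|\delta S\|_*\lesssim\eps^2$. Since $H^{k+4}_{\rho_0}$ is an algebra, we obtain $d_0\lesssim\eps^2$.
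\end{proof}

Theorems \ref{T1} and \ref{T2} will be proved together. We begin by reducing the boundary conditions to evolution equations on the real line. We set
\[
B=P(\bar q^2V),\qquad b=B+\bar B,\qquad M=q^2\bar U-b,\qquad\cT(q)f=2iP\big[q^2\im Q(q^{-2}f)\big].
\]
Because $q^2\bar S$ is holomorphic, we have $Q(q^2\bar U)=\bar B=Qb$. Thus $M$ is holomorphic.

\begin{lemma}\label{L1}
Let $(Z,V,\omega)$ satisfy (i)--(iii) with $n\ge4$, and either \eqref{transport} or \eqref{pv}. Then the free boundary problem is equivalent to $\partial_tZ=q^{-2}M$ together with the second of the equations
\begin{align}
q_t+P(bq_\alpha)&=\tfrac12qB_\alpha+\cR_1,\label{qeq}\\
V_t+P(bV_\alpha)&=2i\sigma q^2P(\bar qq_{\alpha\alpha})+\cT(q)S_t+\cR_2,\label{Veq}
\end{align}
where
\begin{align*}
\cR_1&=\tfrac12P\big(q\bar B_\alpha-q^3\bar U_\alpha\big),\\
\cR_2&=ig(1-q^2)-P(bS_\alpha)+\cT(q)(bU_\alpha)-2i\sigma q^2P(q\bar q_{\alpha\alpha}).
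\end{align*}
Equation \eqref{qeq} is equivalent to $\partial_t(q^{-2})=\partial_\alpha(q^{-2}M)$.
\end{lemma}

\begin{proof}
The surface moves with the fluid if and only if $\partial_tZ+b'Z_\alpha=\bar U$ for a real function $b'$. As $q^2\partial_tZ$ is holomorphic, this forces $Qb'=Q(q^2\bar U)$, that is, $b'=b$ and $\partial_tZ=q^{-2}M$. The differentiated equation reads
\[
q_t=Mq_\alpha-\tfrac12M_\alpha q=-bq_\alpha+\tfrac12qb_\alpha-\tfrac12q^3\bar U_\alpha .
\]
This expression is holomorphic, and applying $P$ gives \eqref{qeq}.

The vorticity equation yields a pressure for which \eqref{euler} holds in the interior. On the surface, the material derivative is $\partial_t+b\partial_\alpha$, and the complex conjugate of the momentum equation becomes
\begin{equation}\label{mom}
U_t+bU_\alpha-ig(1-q^2)=-q^2E,\qquad E=\partial_\alpha(\mathsf p\circ Z)+i(A-g).
\end{equation}
Multiplying by $q^{-2}$ and applying $Q$, we find
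\[
QE=-\cN,\qquad\cN:=Q\big[q^{-2}(S_t+bU_\alpha)\big].
\]
Up to the normalization of $\mathsf p$, the dynamic boundary condition says that $\re E=-\sigma\kappa_\alpha$. It is thus equivalent to
\begin{equation}\label{Eform}
E=-2\sigma P\kappa_\alpha+\bar\cN-\cN .
\end{equation}
Here $\kappa=|q|^2\partial_\alpha\arg Z_\alpha=i(\bar qq_\alpha-q\bar q_\alpha)$. Inserting \eqref{Eform} into \eqref{mom} and applying $P$ gives \eqref{Veq}. Conversely, if \eqref{Veq} holds, the difference $E'$ of the two sides of \eqref{Eform} satisfies $QE'=0$ and $P(q^2E')=0$. Then $q^2E'=P(q^2E')=0$.
\end{proof}

The solution will be obtained as the limit of a regularized problem. We put
\[
(s_1,s_2)=(k+\tfrac12,k)\quad\text{if }\sigma>0,\qquad(s_1,s_2)=(k,k+\tfrac12)\quad\text{if }\sigma=0,
\]
and $\|\cdot\|_s=\|\cdot\|_{s,\rho(t)}$ with $\rho(t)=\rho_0e^{-C_0t}$. The constant $C_0$ will be chosen in Lemma \ref{L9}, and all earlier estimates are independent of it. We choose $R\in(0,1)$ such that the discs $B_{5R}(Y_j(t))$ are disjoint and contained in $\Omega^0_t$ for all $t$.

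For $0<\nu<R$, the unknowns are holomorphic functions $q-1$ and $V$, a point $z_*$, and a flow map $\phi$ on $\spt\omega^\ini$. They determine
\[
Z(w)=z_*+\int_{-i}^wq^{-2}\,dw',\qquad\omega_i=\phi_\#\omega_i^\ini,
\]
and then $u^b$ and $S$ through \eqref{ub} and \eqref{US}. We require that
\begin{equation}\label{approx}
\frac{dz_*}{dt}=(q^{-2}M)(-i),\qquad\partial_t\phi=(K_\nu*\omega+u^b)\circ\phi,\qquad K_\nu(z)=\frac{iz}{2\pi\max\{|z|,\nu\}^2},
\end{equation}
with $z_*(0)=Z^\ini(-i)$ and $\phi(0)=\mathrm{id}$. We also require \eqref{qeq} and \eqref{Veq}, with the terms $\nu\,\delta q_{\alpha\alpha}$ and $\nu\,\delta V_{\alpha\alpha}$ added to their right-hand sides. The distance from the point vortex solution is measured by
\[
d_1=\|\delta q\|_{s_1}+|z_*-Z^0(t,-i)|+\sum_i|X_i-Y_i|,\qquad d=d_1+\|\delta V\|_{s_2}.
\]
We work under the assumption
\begin{equation}\label{boot}
d(t)<c_0,\qquad\spt\omega_i(t)\subset B_R(Y_i(t))\quad\text{for all }i,
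\end{equation}
where $c_0\le1$ is a small constant that depends only on the point vortex solution. The first step is to make sense of $\Psi$ and to control the far field
\[
F_i=u^b+\sum_{j\ne i}K*\omega_j .
\]

\begin{lemma}\label{L2}
Under \eqref{boot}, the map $Z$ has an inverse $\Psi$ close to $\Psi^0$ on the discs $B_{3R}(Y_j)$. On the discs $B_{2R}(Y_j)$, the functions $\Psi$, $\Gamma$ and $\zeta\mapsto G(\cdot,\zeta)\in H^{k+4}_{\rho_0}$ are bounded in $C^3$ and depend in a Lipschitz way on $(q,z_*)$. In particular, they differ from $\Psi^0$, $\Gamma^0$ and $G^0$ by $O(d_1)$. Moreover, $\|F_i\|_{C^2(B_{2R}(Y_i))}\lesssim1$.
\end{lemma}

\begin{proof}
The preimages of the discs $B_{4R}(Y_j(t))$ under $Z^0(t,\cdot)$ lie in a fixed compact subset of $\C_-$. On this set, $|Z-Z^0|\lesssim d_1$. Thus $Z\circ\Psi^0=\mathrm{id}+O(d_1)$ on these discs, and Rouch\'e's theorem provides an inverse on $B_{3R}(Y_j)$ with $|\Psi-\Psi^0|\lesssim d_1$. The same argument compares any two such maps. The holomorphic function $(\Psi(z)-\Psi(\zeta))/(z-\zeta)$ is bounded away from zero on slightly smaller discs, because this is true for $\Psi^0$. The bounds on $\Psi,\Gamma,G$ now follow from Cauchy's estimates. The bound on $F_i$ follows from \eqref{ub}, since the other cores are at distance at least $R$.
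\end{proof}

The regularized problem is locally solvable. Indeed, $S_t$ is expressed through $\partial_t\phi$, $dz_*/dt$ and $q_t$, and the equations for these quantities do not contain $S_t$. By Lemma \ref{L2} and the product estimate \eqref{prod} below, the nonlinearities in the equations for $(\delta q,\delta V,z_*,\phi)$ are locally Lipschitz on $H^{s_1}_\rho\times H^{s_2}_\rho\times\C\times C^0$, with a loss of at most $\frac32$ derivatives. For $t'<t$, the heat semigroup maps $H^{s-3/2}_{\rho(t')}$ to $H^s_{\rho(t)}$ with norm at most $C_\nu(t-t')^{-3/4}$. Duhamel's formula and the contraction principle thus give a solution, which can be continued as long as \eqref{boot} holds with some margin. Iterating the smoothing estimate shows that $\delta q$ and $\delta V$ are locally bounded in $H^{k+3}_{\rho(t)}$ for $t>0$. The velocity in \eqref{approx} is Lipschitz and divergence-free, so that $\|\omega_i(t)\|_{L^p}$ is constant.

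In the following lemmas, we consider this solution on a time interval on which \eqref{boot} holds. No constant depends on $\nu$. We start with the concentration estimate. The bound on $W_2$ and the treatment of the $L^p$ norm follow \cite{MP83,CS21}, and the use of higher moments is borrowed from \cite{ISG99}.

\begin{lemma}\label{L3}
It holds that
\[
W_2\left(\frac{\omega_i}{a_i},\delta_{X_i}\right)\lesssim\eps\qquad\text{and}\qquad\max_{z\in\spt\omega_i}|z-X_i|\lesssim\eps^{1/4}.
\]
\end{lemma}

\begin{proof}
We write $y=z-X_i$ and $I_n=a_i^{-1}\int|y|^n\omega_i\,dz$. Since $K_\nu$ is odd,
\begin{equation}\label{Xdot}
\frac{dX_i}{dt}=\frac1{a_i}\int F_i\,\omega_i\,dz .
\end{equation}
Thus $|F_i(z)-dX_i/dt|\lesssim|y|+I_1$ on $\spt\omega_i$ by Lemma \ref{L2}. Since $K_\nu(y-y')$ is orthogonal to $y-y'$, we also have
\begin{equation}\label{orth}
y\cdot K_\nu(y-y')=y'\cdot K_\nu(y-y'),\qquad|y\cdot K_\nu(y-y')|\le\frac{\min\{|y|,|y'|\}}{2\pi|y-y'|}.
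\end{equation}
Symmetrizing the self-interaction gives
\begin{align*}
\frac{dI_n}{dt}&=\frac n{a_i}\int|y|^{n-2}y\cdot\Big(F_i-\frac{dX_i}{dt}\Big)\omega_i\,dz\\
&\quad+\frac n{2a_i}\iint\big(|y|^{n-2}-|y'|^{n-2}\big)\,y\cdot K_\nu(y-y')\,\omega_i(z)\omega_i(z')\,dz\,dz'.
\end{align*}
The first term is at most $CnI_n$ by Jensen's inequality. For $n=2$, the second term vanishes, and Gronwall's lemma yields $I_2\lesssim\eps^2$. This is the first claim.

For $n\ge4$, estimate \eqref{orth} bounds the second term by $C_nI_1I_{n-3}\le C_n\eps I_n^{1-3/n}$. Hence $I_n^{3/n}\le C_n\eps$ on $[0,T]$, and by Chebyshev's inequality
\[
m:=\int_{\{|y|\ge\eps^{1/4}/2\}}|\omega_i|\,dz\le C_n\eps^{n/12}.
\]
Now consider a particle in $\spt\omega_i$ at a time when $|y|\ge\eps^{1/4}$. We split the self-interaction at $|y'|=|y|/2$. On the inner part we use \eqref{orth}. On the outer part, we use H\"older's inequality where $|y-y'|\le\ell$ and the bound on $m$ elsewhere. This gives
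\[
\frac{d|y|}{dt}\lesssim|y|+\eps+\frac{\eps}{|y|^2}+\ell^{1-2/p}\eps^{-\gamma}+\frac m\ell .
\]
We choose $\ell=\eps^{n/24}$ with $n$ large in terms of $p$ and $\gamma$. The last four terms are then $O(\eps^{1/2})$, so that $d|y|/dt\lesssim|y|$. The second claim follows.
\end{proof}

Next we examine what the surface sees of the cores.

\begin{lemma}\label{L4}
It holds that $\|\delta S\|_*\lesssim d_1+\eps^2$ and $\|S\|_*+\|S_t\|_*\lesssim1$. Moreover,
\[
\sum_i\Big|\frac d{dt}(X_i-Y_i)\Big|+\Big|\frac d{dt}\big(z_*-Z^0(t,-i)\big)\Big|\lesssim d+\eps^2 .
\]
\end{lemma}

\begin{proof}
Let $f$ be a $C^2$ function on $B_{2R}(Y_j)$ with values in a Banach space. Taylor expansion around $X_j$ and Lemma \ref{L3} give
\begin{equation}\label{taylor}
\Big\|\int f\,\omega_j\,dz-a_jf(Y_j)\Big\|\lesssim\|f\|_{C^2}\big(\eps^2+|X_j-Y_j|\big).
\end{equation}
With $f=G$ and Lemma \ref{L2}, we obtain the bounds on $\delta S$ and $S$. With $f=\Gamma(z,\cdot)$ and $f=K(z-\cdot)$, we find $|F_i(Y_i)-dY_i/dt|\lesssim d+\eps^2$. Applying \eqref{taylor} once more in \eqref{Xdot} gives the estimate for $X_i$. The estimate for $z_*$ follows from $\|\delta(q^{-2}M)\|_{L^2}\lesssim d+\|\delta S\|_*$, because evaluation at $-i$ is bounded on holomorphic functions.

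It remains to bound $S_t$. By \eqref{qeq} and \eqref{approx}, we have $\|q_t\|_{L^2}+|dz_*/dt|\lesssim1$. Hence $\partial_t\Psi=-\Psi'\,(\partial_tZ)\circ\Psi$ is bounded on the discs, and so is $\|\partial_tG\|_*$. Writing $\nabla$ for the gradient in $\zeta$, we compute
\begin{equation}\label{St}
\begin{split}
S_t&=\sum_i\int(\partial_tG+F_i\cdot\nabla G)\,\omega_i\,d\zeta\\
&\quad+\frac12\sum_i\iint K_\nu(\zeta-\zeta')\cdot\big(\nabla G(\cdot,\zeta)-\nabla G(\cdot,\zeta')\big)\,\omega_i(\zeta)\omega_i(\zeta')\,d\zeta\,d\zeta'.
\end{split}
\end{equation}
The last kernel is bounded in $H^{k+4}_{\rho_0}$, because $|K_\nu(z)|\le1/(2\pi|z|)$ and $G$ is bounded in $C^2$.
\end{proof}

We now turn to the surface, for which we need three elementary estimates.

\begin{lemma}\label{L5}
Let $s,j\ge0$. Uniformly in $\rho\in[0,\rho_0]$, we have
\begin{align}
\|fh\|_s&\lesssim\|f\|_s\|h\|_1+\|f\|_1\|h\|_s,\label{prod}\\
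\|P(\bar fh)\|_s+\|Q(fh)\|_s&\lesssim\|f\|_{1-j}\|h\|_{s+j}&&\text{if }f=Pf,\label{shield}\\
|\re\langle hf_\alpha,f\rangle_s|&\lesssim\|h\|_s\big(\|f\|_s^2+\rho\|f\|_{s+\vartheta/2}^2\big)&&\text{if $h$ is real and }s\ge2.\label{comm}
\end{align}
\end{lemma}

\begin{proof}
Let $m_s(\xi)=e^{\rho\jb\xi^\vartheta}\jb\xi^s$. We use Young's inequality and $\|m_{s}\hat f\|_{L^1}\lesssim\|f\|_{s+1}$. Estimate \eqref{prod} follows from $m_s(\xi_1+\xi_2)\lesssim m_s(\xi_1)m_0(\xi_2)+m_0(\xi_1)m_s(\xi_2)$.

In $P(\bar fh)$, the frequencies $\xi_1$ of $\bar f$ and $\xi_2$ of $h$ satisfy $\xi_1\ge0\ge\xi_1+\xi_2$. Consequently,
\begin{equation}\label{freq}
|\xi_1|\le|\xi_2|\qquad\text{and}\qquad|\xi_1+\xi_2|\le|\xi_2|.
\end{equation}
Thus $m_s(\xi_1+\xi_2)\le\jb{\xi_1}^{-j}m_{s+j}(\xi_2)$. This proves the first bound in \eqref{shield}, and the second is its complex conjugate.

For \eqref{comm}, an integration by parts leaves only the commutator of $h$ with $m_s(D)$, applied to $f_\alpha$. If $|\xi-\eta|\le\jb\eta/2$, the mean value theorem gives
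\[
|m_s(\xi)-m_s(\eta)||\eta|\lesssim m_1(\xi-\eta)\,m_s(\eta)\big(1+\rho\jb\xi^{\vartheta/2}\jb\eta^{\vartheta/2}\big).
\]
Otherwise, the left-hand side is at most $Cm_s(\xi-\eta)m_1(\eta)$.
\end{proof}

Up to and including Lemma \ref{L9}, we use only the following information, and any integer $k\ge6$ and any $\nu\in[0,1]$ are admissible.
\begin{quote}
(H) The pair $(q^0,V^0)$ solves \eqref{qeq}, \eqref{Veq} with source $S^0$. The pair $(q,V)$ solves the regularized equations with source $S$, and $\delta q,\delta V$ are locally bounded in $H^{k+3}_{\rho(t)}$ for $t>0$. The functions $q^0-1$, $1/q^0-1$, $V^0$, $S^0$, $S$ and $S_t$ are bounded in $\|\cdot\|_*$, and $\|\delta q\|_{s_1}+\|\delta V\|_{s_2}\le c_0$.
\end{quote}
The function $\delta S_t$ is not small. We eliminate it by passing to the unknown
\[
\tV=\delta V-\cT(q^0)\,\delta S .
\]
It matters that the operator is frozen at $q^0$, for which additional derivatives are available. Subtracting the two systems gives
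\begin{align}
\partial_t\delta q+\delta P(bq_\alpha)&=\tfrac12\delta(qB_\alpha)+\delta\cR_1+\nu\,\delta q_{\alpha\alpha},\label{dq}\\
\partial_t\tV+\delta P(bV_\alpha)&=2i\sigma\,\delta\big(q^2P(\bar qq_{\alpha\alpha})\big)+\cR_3+\nu\tV_{\alpha\alpha},\label{dV}
\end{align}
where
\[
\cR_3=\delta\cR_2+\big(\cT(q)-\cT(q^0)\big)S_t-\big(\partial_t\cT(q^0)\big)\delta S+\nu\,\partial_\alpha^2\cT(q^0)\delta S .
\]
We set $\mathcal D=\|\delta q\|_{s_1}+\|\tV\|_{s_2}+\|\delta S\|_*$.

\begin{lemma}\label{L6}
We have $\|\delta V-\tV\|_{k+3}\lesssim\|\delta S\|_*$ and $\|\delta B-P(\bar q^2\tV)\|_{k+3}\lesssim\mathcal D$. For $3\le s\le k+1$,
\[
\|\delta B\|_s\lesssim\|\tV\|_s+\mathcal D,\qquad\|\delta\cR_1\|_s\lesssim\|\delta q\|_s+\mathcal D,\qquad\|\cR_3\|_s\lesssim\|\delta q\|_s+\|\tV\|_s+\mathcal D .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{prod}. Since $\delta B=P(\bar q^2\delta V)+P(\overline{\delta(q^2)}\,V^0)$, estimate \eqref{shield} with $j=0$ gives both bounds on $\delta B$. For small $c_0$, the Neumann series for $1/q$ and \eqref{prod} show that $\|\delta(q^n)\|_s\lesssim\|\delta q\|_s$ for each fixed $n\in\mathbb Z$.

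In $\cR_1$ and $\cR_2$, derivatives fall on functions other than $S$ only in the four expressions
\[
P\big((q-1)\bar B_\alpha\big),\qquad P\big((q^3-1)\bar V_\alpha\big),\qquad P\big((q-1)\bar q_{\alpha\alpha}\big),\qquad Q\big((q^{-2}V_\alpha)\,b\big).
\]
In each of them, \eqref{shield} allows us to measure the differentiated factor in $\|\cdot\|_1$. We now write the differences as telescoping sums and use \eqref{prod}. Every term contains one difference, and at most one factor is measured in $\|\cdot\|_s$. If this factor is not the difference, we use $\|q-1\|_s\lesssim1+\|\delta q\|_s$ or $\|b\|_s\lesssim1+\|\tV\|_s$, together with $\mathcal D\lesssim1$. This gives the bounds on $\delta\cR_1$ and $\delta\cR_2$. The other three terms of $\cR_3$ are estimated by \eqref{prod}, using $\|S_t\|_*\lesssim1$ and the bound $\|q^0_t\|_{k+3}\lesssim1$, which follows from \eqref{qeq}.
\end{proof}

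We first treat the case with surface tension. Here the equations are of order $\frac32$, and their subprincipal terms have to be computed exactly. We write $f\equiv_sh$ if $\|f-h\|_s\lesssim\mathcal D$, and we set
\[
r=\partial_\alpha^k\delta q,\qquad v=\partial_\alpha^k\tV,\qquad\lambda=q_\alpha/q .
\]

\begin{lemma}\label{L7}
Let $\sigma>0$. With $\lambda_1=(k-2)\lambda+(2k+2)\bar\lambda$ and $\lambda_2=2k\lambda+k\bar\lambda$, we have
\begin{align*}
r_t+br_\alpha-\nu r_{\alpha\alpha}&\equiv_{1/2}\tfrac12q\bar q^2\,(v_\alpha+\lambda_1v),\\
v_t+bv_\alpha-\nu v_{\alpha\alpha}&\equiv_02i\sigma q^2\bar q\,(r_{\alpha\alpha}+\lambda_2r_\alpha).
\end{align*}
\end{lemma}

\begin{proof}
We write $\partial=\partial_\alpha$. For $s\in\{0,\frac12\}$, $h\in\{q,q^2\}$, $n\ge2$ and holomorphic $f$, we have the expansions
\begin{align}
\big\|\partial^k(hf)-h\partial^kf-kh_\alpha\partial^{k-1}f\big\|_s&\lesssim\|f\|_{k-2+s},\label{leib1}\\
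\big\|\partial^nP(\bar hf)-\bar h\partial^nf-n\bar h_\alpha\partial^{n-1}f\big\|_s&\lesssim\|f\|_{n-2+s}.\label{leib2}
\end{align}
The first is the Leibniz rule, since $h-1$ is bounded in $H^{k+1/2}$. For the second, \eqref{freq} gives
\[
\big|(\xi_1+\xi_2)^n-\xi_2^n-n\xi_1\xi_2^{n-1}\big|\lesssim\xi_1^2|\xi_2|^{n-2}.
\]
This proves \eqref{leib2} with $P$ applied to the two subtracted terms. Their $Q$-parts are controlled by \eqref{shield} with $j=3$ and $j=2$, respectively.

By Lemma \ref{L6} and \eqref{leib2},
\[
\partial^k\delta B\equiv_{1/2}\bar q^2v,\qquad\partial^{k+1}\delta B\equiv_{1/2}\bar q^2\big(v_\alpha+2(k+1)\bar\lambda v\big).
\]
Since $\delta(qB_\alpha)=q\,\delta B_\alpha+\delta q\,B^0_\alpha$, the expansion \eqref{leib1} yields
\[
\partial^k\delta(qB_\alpha)\equiv_{1/2}q\bar q^2\big(v_\alpha+(k\lambda+2(k+1)\bar\lambda)v\big).
\]
In the transport term, $b$ is only bounded in $H^k$, so we must keep the terms in which all derivatives fall on it:
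\[
\partial^k\big(b\,\delta q_\alpha+\delta b\,q^0_\alpha\big)\equiv_{1/2}br_\alpha+q_\alpha\partial^k\delta B+q_\alpha\overline{\partial^k\delta B}.
\]
By \eqref{shield}, both $Q(br_\alpha)$ and $P(q_\alpha\overline{\partial^k\delta B})$ are $\equiv_{1/2}0$. Hence $\partial^k\delta P(bq_\alpha)\equiv_{1/2}br_\alpha+q\bar q^2\lambda v$. Together with \eqref{dq} and Lemma \ref{L6}, this gives the first equation.

In the same way, $\partial^k\delta P(bV_\alpha)\equiv_0bv_\alpha$. Finally, \eqref{shield}, \eqref{leib1} and \eqref{leib2} show that
\[
\partial^k\delta\big(q^2P(\bar qq_{\alpha\alpha})\big)\equiv_0\partial^k\big(q^2P(\bar q\,\delta q_{\alpha\alpha})\big)\equiv_0q^2\bar q\big(r_{\alpha\alpha}+k(2\lambda+\bar\lambda)r_\alpha\big).
\]
The second equation now follows from \eqref{dV} and Lemma \ref{L6}.
\end{proof}

A single complex weight makes these terms cancel.

\begin{lemma}\label{L8}
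Let $\sigma>0$. There is a functional $\cE$, comparable to $\|\delta q\|_{s_1}^2+\|\tV\|_{s_2}^2$, such that $d\cE/dt\lesssim\mathcal D^2$.
\end{lemma}

\begin{proof}
We set $\mu=q^{2k+1}\bar q^{-2}$ and $f=\mu r$, and define
\[
\cE=\int|\mu|^2|v|^2\,d\alpha-4\sigma\im\int\bar ff_\alpha\,d\alpha+L\big(\|\delta q\|_0^2+\|\tV\|_0^2\big).
\]
As $r$ is holomorphic, \eqref{shield} gives $\|Qf\|_{3/2}\lesssim\|r\|_0$. Moreover, $\|f\|_{1/2}$ is comparable to $\|r\|_{1/2}$, and
\[
-\im\int\bar ff_\alpha\,d\alpha=\big\||D|^{1/2}f\big\|_0^2-2\big\||D|^{1/2}Qf\big\|_0^2 .
\]
By interpolation, $\cE$ has the stated size if $L$ is a large constant. The time derivative of the last term of $\cE$ is $O(\mathcal D^2)$ by \eqref{dq} and \eqref{dV}.

For the other terms, we use $\frac d{dt}\im\int\bar ff_\alpha=2\im\int\bar f_tf_\alpha$ and Lemma \ref{L7}. The errors in that lemma contribute $O(\mathcal D^2)$, and so do the terms containing $\mu_t+b\mu_\alpha$, which is bounded in $H^2$. The transport terms are harmless, since $\im\int b|f_\alpha|^2=0$ and $|\re\int|\mu|^2b\,\bar vv_\alpha|\lesssim\|v\|_0^2$. The viscous terms contribute at most
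\[
C\nu\|v\|_0^2-8\sigma\nu\big\||D|^{3/2}f\big\|_0^2+16\sigma\nu\big\||D|^{3/2}Qf\big\|_0^2+C\nu\|f\|_1^2,
\]
which is bounded above by $C\mathcal D^2$ by interpolation.

It remains to consider the coupling terms. Let
\[
J=\int|\mu|^2q^2\bar q\;\bar v\,(r_{\alpha\alpha}+\lambda_2r_\alpha)\,d\alpha .
\]
The first integral in $\cE$ produces $2\re(2i\sigma J)=-4\sigma\im J$. Since $\overline{\mu q\bar q^2}=\bar q^{2k+2}$, the second produces $-4\sigma\im J'$, where
\[
J'=\int\bar q^{2k+2}(\bar v_\alpha+\bar\lambda_1\bar v)f_\alpha\,d\alpha=-\int\bar q^{2k+2}\,\bar v\,\big(f_{\alpha\alpha}+((2k+2)\bar\lambda-\bar\lambda_1)f_\alpha\big)\,d\alpha .
\]
We insert $f=\mu r$. We have $\bar q^{2k+2}\mu=|\mu|^2q^2\bar q$ and
\[
2\frac{\mu_\alpha}\mu+(2k+2)\bar\lambda-\bar\lambda_1=(4k+2)\lambda-4\bar\lambda+(2k+2)\bar\lambda-(2k+2)\lambda-(k-2)\bar\lambda=\lambda_2 .
\]
Therefore $J'=-J+O(\|v\|_0\|r\|_0)$, and the two contributions cancel up to $O(\mathcal D^2)$.
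\end{proof}

Without surface tension, the coupling terms lose half a derivative. Instead of cancelling them, we absorb them by decreasing the Gevrey radius.

\begin{lemma}\label{L9}
Let $\sigma=0$. For a suitable $C_0\lesssim1$, the functional $\cE=\|\delta q\|_{s_1}^2+\|\tV\|_{s_2}^2$ satisfies $d\cE/dt\lesssim\mathcal D^2$.
\end{lemma}

\begin{proof}
We write \eqref{dq} and \eqref{dV} as
\[
\partial_t\delta q+P(b\,\delta q_\alpha)-\nu\,\delta q_{\alpha\alpha}=f_1,\qquad\partial_t\tV+P(b\tV_\alpha)-\nu\tV_{\alpha\alpha}=f_2,
\]
where
\[
f_1=\tfrac12\delta(qB_\alpha)+\delta\cR_1-P(\delta b\,q^0_\alpha),\qquad f_2=\cR_3-P\big(b(\delta V-\tV)_\alpha+\delta b\,V^0_\alpha\big).
\]
By \eqref{shield}, $\|b\|_{k+1/2}\lesssim1$. Lemma \ref{L6} and \eqref{prod} thus give
\[
\|f_1\|_{k-1/4}\lesssim\|\tV\|_{k+3/4}+\mathcal D,\qquad\|f_2\|_{k+1/4}\lesssim\|\delta q\|_{k+1/4}+\mathcal D .
\]
Let $\cE_\tau=\|\delta q\|_{k+\tau}^2+\|\tV\|_{k+1/2+\tau}^2$. The viscous terms have a good sign, and \eqref{comm} yields
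\[
\frac{d\cE}{dt}\le\Big(2\frac{d\rho}{dt}+C_1\rho\Big)\cE_{\vartheta/2}+C_1\big(\cE_{1/4}+\mathcal D^2\big),
\]
with $C_1$ independent of $\rho\in[0,\rho_0]$. We choose $C_0=C_1$. The first term is then at most $-C_1\rho(T)\cE_{\vartheta/2}$. Since $\vartheta/2>1/4$, interpolation gives $\cE_{1/4}\le\rho(T)\cE_{\vartheta/2}+C\cE$, and the claim follows.
\end{proof}

All ingredients for the main results are now in place.

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
\emph{Step 1. Uniform estimates.} As long as \eqref{boot} holds, (H) is satisfied by Lemma \ref{L4}. With $\cE$ from Lemma \ref{L8} or Lemma \ref{L9}, we set
\[
\cG=\cE+|z_*-Z^0(t,-i)|^2+\sum_i|X_i-Y_i|^2+\eps^4 .
\]
Then $d_1^2\lesssim\cG$. Lemma \ref{L4} gives $\|\delta S\|_*^2\lesssim\cG$, and hence $d^2+\mathcal D^2\lesssim\cG$ by Lemma \ref{L6}. The same lemmas show that $\cG(0)\lesssim(d_0+\eps^2)^2$. By Lemmas \ref{L4}, \ref{L8} and \ref{L9}, we have $d\cG/dt\lesssim\cG$. Therefore
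\begin{equation}\label{final}
d(t)+\|\delta S(t)\|_*\lesssim d_0+\eps^2 .
\end{equation}
If $\eps+d_0$ is small, \eqref{final} and Lemma \ref{L3} imply \eqref{boot} with $c_0/2$ and $R/2$ in place of $c_0$ and $R$. The regularized solution thus exists on $[0,T]$ and satisfies these estimates there.

\emph{Step 2. The limit $\nu\to0$.} We keep the data fixed. The functions $q_t$ and $V_t$ are bounded in $L^2$. Because $p>2$, the velocity in \eqref{approx} is bounded uniformly in $\nu$. By the Arzel\`a--Ascoli theorem, there is a sequence $\nu\to0$ along which, for every $t$, the point $z_*$ converges, $q-1$ and $V$ converge weakly in $H^k$, and $\omega_i$ converges weakly-$*$ in $L^p$.

Weak convergence in $H^s(\R)$ with $s\ge1$ implies local uniform convergence. It is therefore preserved by products, as well as by $P$ and $Q$. The holomorphic extensions converge locally uniformly, and so do $\Psi$, $u^b$ and $K_\nu*\omega$. Thus $S$ and, by \eqref{St}, $S_t$ converge for every $t$. Dominated convergence in the time-integrated equations shows that the limit solves \eqref{transport}, \eqref{qeq} and \eqref{Veq}. It inherits \eqref{final} and the bounds of Lemma \ref{L3}.

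By the last statement of Lemma \ref{L1}, the functions $\partial_tZ$ and $q^{-2}M$ have the same derivative in $w$. They agree at $w=-i$, so they are equal. Integrating in time gives $\|Z-Z^0\|_{L^2}\lesssim d_0+\eps^2$. Since $\partial_w(Z-Z^0)$ is uniformly small in $\C_-$, property (ii) passes from $Z^0$ to $Z$. In particular, $\Psi$ is the restriction of the global inverse of $Z$. By Lemma \ref{L1}, we have constructed a regular solution of order $k$. The estimates of both theorems follow from \eqref{final}, Lemma \ref{L3} and the triangle inequality.

\emph{Step 3. Uniqueness for $p=\infty$.} Consider two regular solutions of order $k$ with bounded vorticity and the same data. By continuity, it suffices to show that they agree for a short time. In this step, $\delta$ denotes their difference, and constants may depend on both solutions.The velocities are log-Lipschitz, so the vorticities are transported by flows $\phi$ and $\phi'$. Let $\eta=\int|\phi-\phi'||\omega^\ini|\,dz$. The sources and their time derivatives are bounded in $\|\cdot\|_*$, because the velocities are bounded on the compact supports of the vorticities. For a short time, (H) therefore holds with $k-4$ in place of $k$, with $\nu=0$, and with one of the solutions in the role of $(q^0,V^0)$. As in Lemma \ref{L2}, we have $\|\delta S\|_*\lesssim\|\delta Z\|_{L^2}+\eta$, and Lemma \ref{L1} gives $\|\partial_t\delta Z\|_{L^2}\lesssim\mathcal D$. The classical estimate for the Biot--Savart kernel acting on bounded vorticity \cite[Section 2.3]{MP94}, together with \eqref{ub}, yields
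\[
\frac{d\eta}{dt}\lesssim\eta\log\Big(2+\frac1\eta\Big)+\|\delta Z\|_{L^2}+\|\delta V\|_{L^2}.
\]
Hence $\cG=\cE+\|\delta Z\|_{L^2}^2+\eta^2$ satisfies $d\cG/dt\lesssim\cG\log(2+1/\cG)$ and $\cG(0)=0$. By Osgood's lemma, $\cG$ vanishes.
\end{proof}

\begin{remark}\label{R2}
The same scheme constructs point vortex solutions. Take an initial state that satisfies (ii) and (iii), with $Z-w$ holomorphic and $q-1,\,q^{-1}-1,\,V\in H^{k+4}_{\rho_0}$. Use this state, independent of time, as the reference, and replace the cores by atoms. The reference solves \eqref{qeq} and \eqref{Veq} up to residuals that are bounded in $H^{k+2}_{\rho_0}$, and the atoms move with bounded speed. The inequality of Step 1 thus becomes $d\cG/dt\lesssim\cG+1$ with $\cG(0)=0$. Hence \eqref{boot} holds on a short interval that is independent of $\nu$, and Step 2 gives a point vortex solution of order $k$ on it. Since $k\ge10$ is arbitrary, this provides the solutions assumed in Section \ref{S2}.
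\end{remark}

Finally, we compute the Taylor coefficient.

\begin{proof}[Proof of Proposition \ref{P1}]
At $t=0$ we have $q=1$, $b=0$, $u^b=0$ and $M=\bar S$. By \eqref{Eform}, $A=g-2\im S_t$. Moreover, $\partial_t\Psi=-M$, so that
\[
\partial_tG(\alpha,\zeta)=-\frac1{2\pi i}\left(\frac{M'(\zeta)}{\alpha-\zeta}+\frac{M(\zeta)}{(\alpha-\zeta)^2}\right).
\]
The point vortex is initially at rest, and $M^0(w)=ia/(2\pi(w-i))$. Hence
\[
S^0_t(\alpha)=a\,\partial_tG^0(\alpha,-i)=-\frac{a^2}{16\pi^2}\left(\frac1{\alpha+i}+\frac{2i}{(\alpha+i)^2}\right).
\]
Thus $|S^0_t|\le3a^2/(16\pi^2)=\im S^0_t(0)$, which gives the statement on $A^0$.

For the core, we use \eqref{St} with $K$ in place of $K_\nu$. The first integral tends to $S^0_t$. Since $G$ is holomorphic in $\zeta$, the second term equals
\[
\frac i{4\pi}\iint\frac{\partial_\zeta G(\alpha,\zeta)-\partial_\zeta G(\alpha,\zeta')}{\bar\zeta-\bar\zeta'}\,\omega^\ini(\zeta)\,\omega^\ini(\zeta')\,d\zeta\,d\zeta' .
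\]
As $\eps\to0$, it converges to
\[
\frac{ia^2\Theta}{4\pi}\,\partial_\zeta^2G(\alpha,-i)=\frac{a^2\Theta}{4\pi^2(\alpha+i)^3}.
\]
At $\alpha=0$, this contributes $-a^2\re\Theta/(2\pi^2)$ to $A$.
\end{proof}

\end{document}
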